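\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\fw}{\mathfrak w}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bq}{\mathbf q}
\newcommand{\one}{\mathbf 1}

\title[]{Gaussian Free Field and extreme heights for $q$-Racah lozenge tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

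\begin{abstract}
We consider random lozenge tilings of a hexagon with a $q$-Racah weight. Duits, Duse and Liu used recurrence coefficients to prove that the height function concentrates and, for nonsingular weights, has Gaussian Free Field fluctuations. We sharpen both statements. The fluctuations converge to the Gaussian Free Field, locally in every Sobolev space of negative order, if and only if all sides tend to infinity and $q\to1$. No rates are needed, and singular and trigonometric weights are included. When the sides are of order $n$ and $\log q=O(1/n)$, the largest deviation of the height function from its mean over the whole hexagon is $(\sqrt2/\pi+o(1))\log n$. This appears to be new even for uniform tilings. We also prove a variance bound that holds for every orthogonal polynomial ensemble. It extends the Central Limit Theorem for convergent recurrence coefficients from $C^1$ test functions to the Besov space $B^{1/2}_{2,1}$, and neither the exponent $1/2$ nor the index $1$ can be improved.
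\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The height function of a large random tiling is expected to look like a deterministic surface plus a Gaussian Free Field. For models related to orthogonal polynomials, Breuer and Duits \cite{BD1,D} showed how to derive the Gaussian fluctuations from the recurrence coefficients. Duits, Duse and Liu \cite{DDL} carried this out for the $q$-Racah tilings of Borodin, Gorin and Rains \cite{BGR}. In this paper we ask how far the Gaussian description reaches: for which parameters it holds, for which test functions, and whether it also predicts the extreme values of the height.

\subsubsection*{Tilings of a hexagon with $q$-Racah weight}

Let the hexagon have sides $\mathbf a=n$, $\bb$ and $\bc$, and put $T=\bb+\bc$ and $U=n+T/2$. We draw it as
$$
\{(s,u):\ 0\le s\le T,\ \ \tfrac12|s-\bb|\le u\le U-\tfrac12|s-\bc|\}.
$$
The vertices of the triangular lattice are the points with $s\in\Z$ and $u\in\frac12(s-\bb)+\Z$. Given a tiling, the midpoint of a vertical lattice edge is called a hole if it is the center of a lozenge, and a particle otherwise. Each vertical lattice line carries $n$ particles. The height $h(s,u)$ is the number of particles below the vertex $(s,u)$ on its line, and $\bar h=h-\E h$.

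The probability of a tiling is proportional to the product of $\fw(u)$ over its holes $(s,u)$. The $q$-Racah weight is a constant multiple of
\begin{equation}\label{eq:weight}
\kappa\bq^{u-T/2}-\kappa^{-1}\bq^{T/2-u},\qquad \bq=e^{2\eta}.
\end{equation}
To treat all cases at once, we call a real function $\fw$ \emph{admissible} if, for some $\eta\in[0,\infty)\cup i(0,\infty)$,
$$
\fw''=4\eta^2\fw\qquad\text{and}\qquad \fw>0\ \text{ on }(\tfrac12,U-\tfrac12).
$$
These are the real, imaginary and trigonometric weights of \cite{BGR} and their degenerations, such as the uniform and $\bq^{\mathrm{volume}}$ measures. They include the \emph{singular} weights, which vanish at the top or bottom corner of the hexagon, where the arctic curve then has a node. All parameters may depend on $n$.

\subsubsection*{Large hexagons}

The standard scaling regime is
\begin{equation}\label{eq:standard}
\bb\asymp n,\qquad \bc\asymp n,\qquad |\eta|=O(1/n).
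\end{equation}
In this regime Dimitrov and Knizel \cite{DK} found the limit shape and the fluctuations on one vertical line. Gorin and Huang \cite{GH} obtained the Gaussian Free Field from dynamical loop equations. Theorem 6.4 of \cite{DDL} gives the Gaussian Free Field for nonsingular real and imaginary weights, tested against a special class of functions. It is pointed out there that the argument breaks down for singular weights. For uniform tilings, much more general domains have since been treated \cite{BGG,Hu2}.

Our first result, Theorem~\ref{thm:GFF}, finds the exact range of validity. Take any sequence of admissible models with $n\to\infty$. In the coordinates given by the recurrence coefficients, $\bar h$ converges to the Gaussian Free Field in $H^{-\eps}_{\mathrm{loc}}$ for all $\eps>0$ if and only if
$$
\min(\bb,\bc)\to\infty\qquad\text{and}\qquad \bq\to1 .
$$
In particular the sides may grow at unrelated speeds, and $\bq$ may tend to $1$ arbitrarily slowly.

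Our second result, Theorem~\ref{thm:max}, finds the exact size of the largest fluctuation. For all admissible weights in the regime \eqref{eq:standard},
\begin{equation}\label{eq:maxintro}
\frac{1}{\log n}\max_{(s,u)}|\bar h(s,u)|\longrightarrow\frac{\sqrt2}{\pi}\qquad\text{in probability.}
\end{equation}
The maximum is over the whole hexagon, including the arctic curve, its tangency points and its nodes. For uniform tilings of polygons, concentration up to $n^\eps$ was proved in \cite{Hu1,AH}. A logarithmic bound on the variance leads to an upper bound $O(\log n)$, but it gives neither the constant nor a lower bound. The constant in \eqref{eq:maxintro} is the one suggested by the discrete Gaussian Free Field \cite{BDG}. The closest results that we know concern random matrices: see \cite{ABB,CFLW} for one-dimensional fields and \cite{BF} for unitary Brownian motion. We are not aware of an earlier result of this kind for a dimer model.

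We obtain only the leading term in \eqref{eq:maxintro}, and not the expected correction of order $\log\log n$. We also center by the mean, and do not estimate the distance between $\E h$ and the limit shape.

\subsubsection*{Linear statistics and recurrence coefficients}

The particles on a vertical line form an orthogonal polynomial ensemble, and much of our analysis holds for such ensembles in general. Theorem~\ref{thm:var} bounds the variance of a linear statistic by a Besov norm of order $1/2$, with no assumption on the weight. It combines a resolvent bound of the kind used in \cite{BD2} with a Littlewood--Paley decomposition, which was used for Wigner matrices in \cite{SW,LS}. See also \cite{Z} for Gaussian $\beta$-ensembles. As a consequence, the Central Limit Theorems of \cite{BD1,D,DDL} hold with optimal regularity and without a tail condition.

For \eqref{eq:maxintro} we need exponential moments on all scales. The key point is that an exponential tilt of an orthogonal polynomial ensemble is again such an ensemble. If the recurrence coefficients vary slowly, each mesoscopic scale contributes the Gaussian amount to the tilted variance. On the scales where this information is lost, a bound on Zolotarev numbers \cite{BT} shows that the contribution is at most twice as large. This is just enough at the nodes. The lower bound uses Kistler's multiscale second moment method \cite{Ki}, as in \cite{ABB}, together with two concentration estimates that come from superposing two tilings.

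\subsubsection*{Overview of the paper}

Section~\ref{sec:general} contains the statements for general ensembles, and Section~\ref{sec:proofs} their proofs. In Section~\ref{sec:tiling} we return to the hexagon, state the two results above and prove the first. The second is proved in Section~\ref{sec:max}. Computations with the $q$-Racah coefficients are collected in Appendix~\ref{app}. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Fluctuations for orthogonal polynomial ensembles}\label{sec:general}

Let $w$ be a measure on $\R$ with finite moments and more than $n$ points in its support. The associated orthogonal polynomial ensemble is the law of $n$ points proportional to
$$
\prod_{i<j}(x_i-x_j)^2\,dw(x_1)\cdots dw(x_n).
$$
The orthonormal polynomials, with positive leading coefficients, satisfy
$$
xp_k=a_{k+1}p_{k+1}+b_kp_k+a_kp_{k-1}.
$$
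We call the ensemble \emph{normalized} if $a_n=1$ and $b_n=0$, which can be arranged by an affine change of variable. We write $X(f)=\sum_jf(x_j)$ and $\bar X(f)=X(f)-\E X(f)$.

\subsection{A bound for the variance}

Let $f=\sum_{j\ge0}f_j$ be a Littlewood--Paley decomposition, so that $f_j$ has frequencies in $[-2^{j+1},2^{j+1}]$. The norm of $f$ in $B^{1/2}_{2,r}$ is the $\ell^r$ norm of the sequence $2^{j/2}\|f_j\|_{L^2}$, and $B^{1/2}_{2,2}=H^{1/2}$. Put $\B=B^{1/2}_{2,1}$. We recall that $H^{1/2+\eps}\subset\B\subset C_0(\R)$, that $C_c^\infty$ is dense in $\B$, and that
\begin{equation}\label{eq:interp}
\|f\|_\B^2\le C\|f\|_{L^2}\|f\|_{H^1}.
\end{equation}

\begin{theorem}\label{thm:var}
There is an absolute constant $C$ such that $\Var X(f)\le C\|f\|_\B^2$ for every orthogonal polynomial ensemble and every $f\in\B$.
\end{theorem}

The class of ensembles is invariant under affine maps, so the same bound holds for all translates and dilates of $f$.

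\subsection{Extended ensembles}

Fix $N$, and consider $N$ normalized ensembles with weights $w_m$, polynomials $p_k^{(m)}$ and linear statistics $X_m$. An extended ensemble is a joint law proportional to
\begin{multline}\label{eq:extended}
\det\big(p^{(1)}_{i-1}(x^{(1)}_j)\big)\prod_{m=1}^{N-1}\det\Big(\sum_{k}D^{(m)}_kp_k^{(m)}(x_i^{(m)})\,p_k^{(m+1)}(x_j^{(m+1)})\Big)\\
\times\det\big(p^{(N)}_{i-1}(x^{(N)}_j)\big)\prod_{m,j}dw_m(x_j^{(m)}),
\end{multline}
where $D_k^{(m)}>0$ and $1\le i,j\le n$. Let $\mathcal C$ be the space of $C^1$ functions whose derivative grows at most polynomially, and set $\hat f(k)=\frac1\pi\int_0^\pi f(2\cos\theta)\cos k\theta\,d\theta$.

\begin{theorem}\label{thm:CLT}
Suppose that there are $\tau_1<\dots<\tau_N$ such that, for all $m$ and each fixed $j\in\Z$,
\begin{equation}\label{eq:limits}
a^{(m)}_{n+j}\to1,\qquad b^{(m)}_{n+j}\to0,\qquad D^{(m)}_{n+j}/D^{(m)}_{n+j-1}\to e^{\tau_m-\tau_{m+1}}
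\end{equation}
as $n\to\infty$. Let $f_1,\dots,f_N\in\B+\mathcal C$ be real. Then $(\bar X_m(f_m))_{m=1}^N$ converges in distribution to a centered Gaussian vector with covariances
$$
\sum_{k\ge1}ke^{-k|\tau_l-\tau_m|}\hat f_l(k)\hat f_m(k).
$$
The same holds if the $f_m$ are perturbed by functions that tend to zero in $\B$.
\end{theorem}

In \cite[Theorem 2.5]{DDL} the test function is composed with an $n$-dependent change of variable. By \eqref{eq:interp}, this is covered whenever the resulting perturbation has fixed compact support, tends to zero uniformly and has bounded Lipschitz constant. The Lipschitz constant does not have to tend to zero.

The regularity in Theorem~\ref{thm:CLT} cannot be lowered for any sequence of finite ensembles, and in particular not for the $q$-Racah ensembles.

\begin{proposition}\label{prop:sharp}
Let $N=1$, assume \eqref{eq:limits}, and suppose that all weights have finite support. For every $r>1$ there is $f\in C_0(\R)\cap B^{1/2}_{2,r}$ such that $\bar X(f)$ is not tight as $n\to\infty$.
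\end{proposition}

\subsection{Exponential moments of the counting function}

We call a normalized ensemble with finite support \emph{$L$-regular} if
$$
|a_{k+1}-a_k|+|b_{k+1}-b_k|\le 1/L\qquad\text{for }|k-n|\le L.
$$
It is part of the definition that these coefficients exist.

\begin{theorem}\label{thm:count}
Consider an $L$-regular ensemble and a point $x_0$ in the convex hull of its support. Let $\epsilon_0>0$ be the distance from $x_0$ to the support, and let $\rho$ be the distance from $x_0$ to the nearer end of the convex hull. Then, for fixed $\lambda\in\R$,
$$
\log\E\exp\big(\lambda\bar X(\one_{(-\infty,x_0]})\big)\le\frac{\lambda^2}{4\pi^2}\log\max\Big(L,\frac{\sqrt{\min(\rho,1)}}{L\epsilon_0^2}\Big)+o(\log L)
$$
as $L\to\infty$, uniformly in the ensemble and in $x_0$.
\end{theorem}

\section{Proofs of the general theorems}\label{sec:proofs}

\subsection{Preliminaries}

Let $P$ be the orthogonal projection in $L^2(w)$ onto the polynomials of degree less than $n$. Let $K(x,y)$ be its kernel and $Q=I-P$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm and put $d\nu=\frac12K(x,y)^2dw(x)dw(y)$. Since the ensemble is determinantal with kernel $K$,
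\begin{equation}\label{eq:var}
\Var X(f):=\E|\bar X(f)|^2=\|QfP\|_2^2=\tfrac12\|[f,P]\|_2^2=\iint|f(x)-f(y)|^2d\nu .
\end{equation}
In particular $\iint(x-y)^2d\nu=a_n^2$, so that
\begin{equation}\label{eq:lip}
\Var X(f)\le\|f'\|_\infty^2\qquad\text{for a normalized ensemble.}
\end{equation}
Set $r_z(x)=(x-z)^{-1}$.

\begin{lemma}\label{lem:local}
For every ensemble and $z\notin\R$ we have $\Var X(r_z)\le(2\Im z)^{-2}$. Moreover, there is an absolute constant $C$ such that, for every bounded interval $I$,
\begin{equation}\label{eq:local}
\iint_{x\in I}\min\big(1,|x-y|^2/|I|^2\big)\,d\nu\le C .
\end{equation}
\end{lemma}

\begin{proof}
If $\deg p<n$, then $r_zp-p(z)r_z$ is a polynomial of degree less than $n$. Hence $Qr_zP$ has rank at most one. The values of $r_z$ lie on a circle of radius $|2\Im z|^{-1}$, and subtracting the center from $r_z$ does not change $Qr_zP$. This proves the first claim. For the second, take $z=x_I+i|I|$, where $x_I$ is the midpoint of $I$. For $x\in I$ we then have
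$$
|r_z(x)-r_z(y)|=\frac{|x-y|}{|x-z||y-z|}\ge \frac{c}{|I|}\min\Big(1,\frac{|x-y|}{|I|}\Big),
$$
and we conclude by \eqref{eq:var}.
\end{proof}

For bounded real $g$, tilting the law by $e^{X(g)}$ gives the ensemble with weight $e^gw$. We indicate it by a subscript $g$. Thus
\begin{equation}\label{eq:laplace}
\log\E e^{\bar X(g)}=\int_0^1(1-t)\Var_{tg}X(g)\,dt.
\end{equation}

\begin{lemma}\label{lem:tilt}
Let $f,\chi$ be bounded, and let $g,g'$ be real with $\|g\|_\infty,\|g'\|_\infty\le M$.
\begin{enumerate}
\item[(a)] $\Var_gX(f)\le e^{8M}\Var X(f)$, and hence $\log\E e^{\bar X(g)}\le e^{8M}\Var X(g)$.
\item[(b)] If $f,\chi$ are real, $f=f\chi$ and $(g-g')\chi=0$, then
$$
\Big|\sqrt{\Var_gX(f)}-\sqrt{\Var_{g'}X(f)}\Big|\le C_M\|f\|_\infty\sqrt{\Var X(\chi)}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_g$ be the orthogonal projection in $L^2(w)$ onto $e^{g/2}\operatorname{Ran}P$. Then $\Var_gX(f)=\frac12\|[f,P_g]\|_2^2$. Put $v=g-g'$, $P_t=P_{g'+tv}$ and $Q_t=I-P_t$. We have
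$$
\dot P_t=\tfrac12(P_tvQ_t+Q_tvP_t)=\tfrac12[P_t,[P_t,v]].
$$
Since $f$ commutes with $v$, it follows that $\|[f,\dot P_t]\|_2\le4\|v\|_\infty\|[f,P_t]\|_2$. Gronwall's inequality with $g'=0$ gives (a).

If $\chi v=0$, then $\chi\dot P_t=\frac12[\chi,P_t]v(Q_t-P_t)$. By (a), $\|\chi(P_g-P_{g'})\|_2\le C_M\sqrt{\Var X(\chi)}$. Finally, $\|[f,P_g-P_{g'}]\|_2\le2\|f\|_\infty\|\chi(P_g-P_{g'})\|_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:var}}

Let $\delta=2^{-j}$ and partition $\R$ into intervals $I$ of length $\delta$. Put $M_I=\sup_{3I}(|f_j|^2+\delta^2|f_j'|^2)$, where $3I$ is the concentric interval of triple length. For $x\in I$ and $y\in I'$ we have
$$
|f_j(x)-f_j(y)|^2\le2(M_I+M_{I'})\min(1,|x-y|^2/\delta^2).
$$
We apply \eqref{eq:local}, then the Sobolev inequality on each $3I$, and then Bernstein's inequality:
$$
\Var X(f_j)\le C\sum_IM_I\le\frac C\delta\big(\|f_j\|_{L^2}^2+\delta^2\|f_j'\|_{L^2}^2+\delta^4\|f_j''\|_{L^2}^2\big)\le C2^j\|f_j\|^2_{L^2}.
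$$
The series $\sum f_j$ converges uniformly, so the theorem follows by adding standard deviations. \qed

\subsection{Proof of Theorem~\ref{thm:CLT} and Proposition~\ref{prop:sharp}}

\begin{proof}[Proof of Theorem~\ref{thm:CLT}]
For polynomials $f_m$ the statement is known under \eqref{eq:limits} alone; see \cite[Section 5]{D} and \cite[Section 4.5]{DDL}. We extend it in two steps.

As in \cite{Ha}, the Christoffel--Darboux formula gives, for each of the $N$ ensembles,
$$
\Var X(f)\le2\iint\Big|\frac{f(x)-f(y)}{x-y}\Big|^2p_n(x)^2p_{n-1}(y)^2\,dw(x)dw(y).
$$
By \eqref{eq:limits}, all moments of $p_n^2w$ and $p_{n-1}^2w$ converge to those of the arcsine law on $[-2,2]$. For $f\in\mathcal C$ the difference quotient is continuous and polynomially bounded, so
$$
\limsup_{n\to\infty}\Var X(f)\le2\max_{[-2,2]}|f'|^2.
$$
By Fatou's lemma, $\sum k\hat f(k)^2$ obeys the same bound, first for polynomials and then for all $f\in\mathcal C$. Approximating $f'$ uniformly on $[-2,2]$ by polynomials therefore proves the theorem for $\mathcal C$.

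Next we approximate elements of $\B$ by elements of $C_c^\infty\subset\mathcal C$, and repeat the argument with the bound of Theorem~\ref{thm:var}. That bound also gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Take $\psi\in C_c^\infty$ with $0\le\psi\le1=\psi(0)$, and set $\psi_M=M^{-1}\sum_{i=M+1}^{2M}\psi(2^i\,\cdot)$. The $j$-th Littlewood--Paley piece of $\psi(2^i\,\cdot)$ has $L^2$ norm at most $C2^{-j/2}2^{-|i-j|}$. Hence $\psi_M$ has norm $O(M^{1/r-1})$ in $B^{1/2}_{2,r}$. Using translates of $\psi_M$ with $M$ large, any function bounded by $1$ on a finite set extends to an element of norm at most $2$ of the Banach space $C_0\cap B^{1/2}_{2,r}$.

There are smooth $g$ with $|g|\le1$ and $\sum k\hat g(k)^2$ arbitrarily large, for instance smoothed step functions. We extend the restriction of such a $g$ to the support of $w$ and use Theorem~\ref{thm:CLT}. This shows that the continuous seminorms $f\mapsto\sqrt{\Var X(f)}$ on $C_0\cap B^{1/2}_{2,r}$ are not uniformly bounded in $n$. By the Banach--Steinhaus theorem there is $f$ with $\Var X(f)\to\infty$ along a subsequence. Along it, $\bar X(f)/\sqrt{\Var X(f)}$ has bounded fourth moment by Lemma~\ref{lem:tilt}(a). The Paley--Zygmund inequality then excludes tightness.
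\end{proof}

\subsection{Mesoscopic scales}

From here on the ensemble is $L$-regular. Let $J$ be its Jacobi matrix in the basis $e_k=p_k$, and let $R(z)=(J-z)^{-1}$. Let $J_-$ and $J_+$ be the blocks of $J$ with indices $k<n$ and $k\ge n$, and let $R_\pm(z)$ be their resolvents. Put $m_-=(R_-)_{n-1,n-1}$ and $m_+=(R_+)_{n,n}$. Block inversion gives
\begin{equation}\label{eq:schur}
\begin{gathered}
PRP=(J_--z-m_+e_{n-1}e_{n-1}^{\top})^{-1},\\
QRP=-\frac{(R_+e_n)(R_-e_{n-1})^{\top}}{1-m_+m_-},\qquad R_{nn}=\frac{m_+}{1-m_+m_-}.
\end{gathered}
\end{equation}
We also have $\|R_+e_n\|^2=\Im m_+/\Im z$ and $\|R_-e_{n-1}\|^2=\Im m_-/\Im z$.

Let $m=m(z)$ be the root of $m^2+zm+1=0$ with $|m|<1$, and put $d(z)=\min(1,|z-2|,|z+2|)$. For $0<\Im z\le4$ we have the elementary relations $|m|\asymp(1+|z|)^{-1}$, $|m'/m|=|z^2-4|^{-1/2}$, $|1-m^2|\ge\Im m$, and
\begin{equation}\label{eq:free}
1-|m|^2=\frac{|m|^2\Im z}{\Im m}\asymp
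\begin{cases}\Im z/\sqrt{d(z)},&|\Re z|\le2,\\ \sqrt{d(z)},&|\Re z|\ge2.\end{cases}
\end{equation}

\begin{lemma}\label{lem:weyl}
If $0<\Im z\le2$ and $L\sqrt{d(z)}\,\Im z\ge\log^2L$, then $m_\pm(z)=m(z)+o(\Im m(z))$, uniformly as $L\to\infty$. If in addition $\Re z\ge2$, then $\Var X(r_z)\le C|z-2|^{-2}$.
\end{lemma}

\begin{proof}
For $J_+$ put $(\alpha_j,\beta_j)=(a_{n+j},b_{n+j})$, and for $J_-$ put $(\alpha_j,\beta_j)=(a_{n-j},b_{n-1-j})$. In both cases we relabel the basis by $j\ge0$. Let $d=d(z)$ and $\gamma=1-|m|^2$, and let $j_0=\lfloor cLd\rfloor$ with $c$ small. For $j\le j_0$ define
$$
z_j=(z-\beta_j)/\alpha_j,\qquad\omega_j=-m(z_j),\qquad\psi_j=\omega_0\omega_1\cdots\omega_j,
$$
and put $\psi_j=0$ for $j>j_0$. Since $|z_j-z|\le Ccd(1+|z|)$ and $\Im z_j\asymp\Im z$, the relations above give
$$
1-|\omega_j|^2\asymp\gamma,\qquad|\alpha_{j+1}\omega_{j+1}-\alpha_j\omega_j|\le \frac{C}{L\sqrt d},\qquad|\omega_0+m|\le\frac{C|m|^2}{L\sqrt d}=o(\Im m).
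$$
Because $\alpha_j(\omega_j+\omega_j^{-1})=z-\beta_j$ and $\alpha_0=1$, we have $(J_\pm-z)\psi=-e_0+\xi$. Here $\xi_j=(\alpha_{j+1}\omega_{j+1}-\alpha_j\omega_j)\psi_j$ for $j<j_0$, the next two entries are $O(|\psi_{j_0}|)$, and the others vanish. Now $|\psi_j|^2\le C|m|^2e^{-c\gamma j}$ and $\gamma j_0\ge c\log^2L$. Therefore
$$
\|\xi\|^2\le\frac{C|m|^2}{\gamma L^2d}=\frac{C\Im m}{L^2d\,\Im z}.
$$
Applying $R_\pm$ and taking the entry with index $0$, we find
$$
|m_\pm+\omega_0|\le\|R_\pm e_0\|\,\|\xi\|\le\frac{C\sqrt{\Im m_\pm\Im m}}{L\sqrt d\,\Im z}\le\frac{C\sqrt{\Im m_\pm\Im m}}{\log^2L}.
$$
This implies the first claim. The second follows from \eqref{eq:free}, since by \eqref{eq:schur}
\[
\Var X(r_z)=\frac{\Im m_+\Im m_-}{(\Im z)^2|1-m_+m_-|^2}\le\frac{C|m|^4}{(1-|m|^2)^4}.\qedhere
\]
\end{proof}

The next lemma is a mesoscopic Central Limit Theorem; compare \cite{BD2,La,Liu}. We need a version that is uniform as one approaches the edge. Put
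$$
d\nu_*=\frac{dx\,dy}{4\pi^2(x-y)^2},\qquad\|f\|_*^2=\iint|f(x)-f(y)|^2d\nu_*.
$$

\begin{lemma}\label{lem:meso}
Consider a sequence of $L$-regular ensembles with $L\to\infty$, points $x_0$ with $d=2-|x_0|>0$, and scales $\delta$ such that $\delta/d\to0$ and $L\delta\sqrt d/\log^2L\to\infty$. Then, for real $f\in C_c^\infty$, the variable $\bar X(f((\cdot-x_0)/\delta))$ converges in distribution to $\mathcal N(0,\|f\|_*^2)$.
\end{lemma}

\begin{proof}
Let $\Pi(z)=\prod_j(x_j-z)/\det(J_--z)$. The expectation of $\prod_j\frac{x_j-z}{x_j-z'}$ is the determinant of $I+(z'-z)PR(z')P$. So \eqref{eq:schur} gives
$$
\Gamma(z,z'):=\E\frac{\Pi(z)}{\Pi(z')}=\frac{1-m_-(z)m_+(z')}{1-m_-(z')m_+(z')}.
$$
The Fyodorov--Strahov formula, which holds for all orthogonal polynomial ensembles \cite[Proposition 2.2 and Theorem 3.1]{BOS}, states that
\begin{equation}\label{eq:FS}
\E\prod_{i=1}^k\frac{\Pi(z_i)}{\Pi(z_i')}=\det\Big(\frac{\Gamma(z_i,z_j')}{z_i-z_j'}\Big)\Big/\det\Big(\frac1{z_i-z_j'}\Big).
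\end{equation}
Put $z_i=x_0+\delta\zeta_i$ and $z_i'=x_0+\delta\zeta_i'$, where $\zeta_i$ and $\zeta_i'$ lie on the same side of $\R$. The number $m_0=m(x_0+i0)$ satisfies $|m_0|=1$ and $|1-m_0^2|\asymp\sqrt d$. By Lemma~\ref{lem:weyl}, $m_\pm(x_0+\delta\zeta)$ equals $m_0+o(\sqrt d)$ above the real line and $\overline{m_0}+o(\sqrt d)$ below it, locally uniformly in $\zeta$. Hence $\Gamma\to1$ if its arguments are on the same side of $\R$, and $\Gamma\to0$ otherwise. By Cauchy's determinant formula, \eqref{eq:FS} tends to
$$
\prod_{\Im\zeta_i>0>\Im\zeta_j}\Big(1-\frac{(\zeta_i-\zeta_i')(\zeta_j-\zeta_j')}{(\zeta_i-\zeta_j)(\zeta_i'-\zeta_j')}\Big),
$$
locally uniformly where the $2k$ variables are distinct. The left-hand side of \eqref{eq:FS} is analytic also where they coincide. Cauchy's integral formula on small circles of distinct radii therefore gives the convergence of all derivatives everywhere.

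Now apply $\partial_{\zeta_1}\cdots\partial_{\zeta_k}$ at $\zeta=\zeta'$. We find that the joint moments of the variables $\delta\,\Pi'(z_i)/\Pi(z_i)$ converge to those given by Wick's formula. The covariance is $-(\zeta_i-\zeta_j)^{-2}$ for points on opposite sides of $\R$, and $0$ otherwise. In both cases it equals $(2\pi)^{-2}(\int r_{\zeta_i}r_{\zeta_j}dx)^2$, which is the bilinear form associated with $\|\cdot\|_*^2$. This proves the claim for real linear combinations of the $r_\zeta$. These are dense in $H^1\subset\B$, and Theorem~\ref{thm:var} completes the proof.
\end{proof}

We now allow a tilt that jumps at $x_0$. Define
$$
\Sigma(\delta',\delta'')=\{(x,y):\ x<x_0<y,\ \ \delta'\le y-x<\delta''\}.
$$
By \eqref{eq:local}, $\nu_g(\Sigma(\delta,2\delta))\le C$ for all $\delta$ and $g$.

\begin{proposition}\label{prop:scales}
Let $d=2-|x_0|>0$ and $\log^2L/(L\sqrt d)\le\delta'\le\delta''\le d$. Suppose that $\|g\|_\infty\le M$ and that $g$ is constant on each of the two intervals $\{\delta'\le\pm(x-x_0)\le\delta''\}$. Then, uniformly for fixed $M$ as $L\to\infty$,
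$$
2\nu_g(\Sigma(\delta',\delta''))=\frac1{2\pi^2}\log\frac{\delta''}{\delta'}+o(\log L).
$$
\end{proposition}

\begin{proof}
There are $O(\log L)$ dyadic scales between $\delta'$ and $\delta''$, and each contributes $O(1)$. It therefore suffices to show that $\nu_g(\Sigma(\delta,2\delta))\to(\log2)/4\pi^2$ along any sequence with $\delta'\log L\le\delta\le\delta''/\log L$. We rescale so that $x_0=0$ and $\delta=1$. The claimed limit is then $\nu_*(\Sigma(1,2))$. Passing to a subsequence, we may assume that the two values of $g$ converge.

For each compact subset of $\R\setminus\{0\}$ there is $\chi\in C_c^\infty(\R\setminus\{0\})$ that equals $1$ on it and has $\|\chi\|_*$ as small as we please. Indeed, for a fixed bump function $\phi$, the function $\phi(A^{-1}\log|x|)$ has a radial extension to the plane with Dirichlet energy $O(1/A)$.

Let $f\in C_c^\infty(\R\setminus\{0\})$ be real, and choose such a $\chi$ with $f\chi=f$. For large $L$, the function $g$ agrees on the support of $\chi$ with some $g'$, $\|g'\|_\infty\le M$, that is a combination of two fixed functions in $C_c^\infty$ with convergent coefficients. The pair $(\bar X(f),\bar X(g'))$ is asymptotically Gaussian by Lemma~\ref{lem:meso}. Its exponential moments are bounded, by Theorem~\ref{thm:var} and Lemma~\ref{lem:tilt}(a). An exponential tilt does not change the covariance of a Gaussian vector, so $\Var_{g'}X(f)\to\|f\|_*^2$. Likewise $\Var X(\chi)\to\|\chi\|_*^2$. Since $\|\chi\|_*$ is arbitrarily small, Lemma~\ref{lem:tilt}(b) gives $\Var_gX(f)\to\|f\|_*^2$.

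For $f_1,f_2$ with disjoint supports, $\Cov_g(X(f_1),X(f_2))=-2\iint f_1(x)f_2(y)d\nu_g$. By polarization, $\nu_g\to\nu_*$ vaguely on $\{x<0<y\}$. It remains to control the part of $\Sigma(1,2)$ near the axes. Take $\chi$ as above with $\chi=1$ on $\{\frac12\le|x|\le2\}$. On a small enough neighborhood of the axes in $\Sigma(1,2)$ we have $|\chi(x)-\chi(y)|=1$. Its mass is therefore at most $\Var_gX(\chi)\le e^{8M}\|\chi\|_*^2+o(1)$, which is arbitrarily small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}

Below the mesoscopic range we use a bound that holds for any weight.

\begin{lemma}\label{lem:zolo}
For any ensemble with finite support and $0<\epsilon_0<\delta$,
$$
2\nu\big([x_0-\delta,x_0-\epsilon_0]\times[x_0+\epsilon_0,x_0+\delta]\big)\le\frac1{\pi^2}\log\frac{4\delta}{\epsilon_0}+\frac12 .
$$
\end{lemma}

\begin{proof}
Call the two intervals $E$ and $F$. The left-hand side is $\|Z\|_2^2$, where $Z=\one_EP\one_F=\one_E(P-\frac12)\one_F$ has operator norm at most $\frac12$. Moreover, $xZ-Zx=\one_E[x,P]\one_F$ has rank at most two.

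We use the following result \cite[Theorem 2.1 and Corollary 3.2]{BT}. If $A,B$ are normal matrices with spectra in $E,F$, and $AZ-ZB$ has rank at most two, then the singular values of $Z$ satisfy $\sigma_{1+2k}\le4e^{-\pi^2k/\ell}\sigma_1$, where $\ell=\log(4\delta/\epsilon_0)$. Hence
$$
\|Z\|_2^2\le\frac12\sum_{k\ge0}\min\big(1,16e^{-2\pi^2k/\ell}\big)\le\frac12+\frac{1+\log16}{4\pi^2}\,\ell ,
$$
and $1+\log16<4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By symmetry we may assume $x_0\ge0$. By \eqref{eq:laplace}, it suffices to bound the variance $2\nu_g(\Sigma(0,\infty))$ of the counting function under the tilts $g=t\one_{(-\infty,x_0]}$ with $|t|\le|\lambda|$. Set
$$
d_*=\max(2-x_0,\,L^{-2/3}\log^2L),\qquad\delta'=\frac{\log^2L}{L\sqrt{d_*}},\qquad\delta''=\min(d_*,\rho).
$$

We first show that $\nu_g(\Sigma(\delta'',\infty))=O(1)$. If $\delta''=\rho$, this is \eqref{eq:local}. Otherwise let $(x,y)\in\Sigma(d_*,\infty)$ and $z=v+id_*$. For $v\in[y,y+d_*]$ we have $|r_z(x)-r_z(y)|^2\ge1/(18d_*^2)$. By Lemmas~\ref{lem:local}, \ref{lem:tilt}(a) and \ref{lem:weyl},
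$$
\nu_g(\Sigma(d_*,\infty))\le18d_*\int_{x_0}^\infty\Var_gX(r_{v+id_*})\,dv\le Cd_*\Big(\frac1{d_*}+\int_{2+d_*}^\infty\frac{dv}{(v-2)^2}\Big)\le C.
$$

Next, if $\delta'<\delta''$, then $2\nu_g(\Sigma(\delta',\delta''))\le\frac1{2\pi^2}\log(\delta''/\delta')+o(\log L)$. This is Proposition~\ref{prop:scales} if $d_*=2-x_0$. Otherwise $\delta''/\delta'\le\log L$, and there are only $O(\log\log L)$ dyadic scales.

Finally, the pairs with $y-x<\min(\delta',\delta'')$ are covered by Lemma~\ref{lem:zolo}. Up to an error $o(\log L)$, the variance is thus at most
$$
\frac1{2\pi^2}\Big(\log_+\frac{\delta''}{\delta'}+2\log_+\frac{\min(\delta',\delta'')}{\epsilon_0}\Big)\le\frac1{2\pi^2}\log\max\Big(1,\frac{\delta''}{\delta'},\frac{\delta'\delta''}{\epsilon_0^2}\Big).
$$
Since $\delta''/\delta'\le L$ and $\delta'\delta''\le L^{-1}\sqrt{2\min(\rho,1)}\,\log^2L$, the theorem follows.
\end{proof}

\section{Lozenge tilings of a hexagon: main results}\label{sec:tiling}

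\subsection{The $q$-Racah process}

Let $\mu$ be a primitive of $\fw$, and put $[x]=\sinh(\eta x)/\eta$, with $[x]=x$ if $\eta=0$. If $\eta$ is imaginary, admissibility forces $|\eta|\le\pi/(2U-2)$. So in all cases $[x]>0$ for $0<x<2U-2$.

In the proofs we assume that $\fw>0$ on the closed interval $[\frac12,U-\frac12]$. This is no restriction. For fixed $n$ the law of the tiling and the coordinates below are continuous in $\fw$, and we may replace $\fw(u)$ by $\fw((1-t_n)u+t_nU/2)$ with $t_n>0$ arbitrarily small.

We use the following description from \cite[Theorems 4.1 and 7.5]{BGR}; see also \cite[Section 6.1]{DDL}. The images under $\mu$ of the particles on the line $s$ form an orthogonal polynomial ensemble for the $q$-Racah weight. The joint law on several lines has the form \eqref{eq:extended}. Between the lines $s<s'$ the coefficients are, up to a factor independent of $k$,
$$
D_k=\prod_{r=s}^{s'-1}\sqrt{[n+r-k]\,[n+T-r-1-k]},
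$$
and $k$ runs over the degrees available on both lines. The product telescopes:
\begin{equation}\label{eq:D}
\frac{D_{n+j}}{D_{n+j-1}}=e^{\tau_j(s)-\tau_j(s')},\qquad\tau_j(s)=\frac12\log\frac{[s-j]}{[T-s-j]},\qquad\tau_j'(s)=\frac{[T-2j]}{2[s-j][T-s-j]}.
\end{equation}
In particular $D_k$ is nonincreasing in $k$.

Put $\ell(s)=\min(n,\bb,\bc,s,T-s)$. For $|k-n|\le\ell(s)/2$, the recurrence coefficients on the line $s$ are
\begin{equation}\label{eq:rec}
a_k(s)^2=A_{k-1}C_k,\qquad b_k(s)=\mu\big(\tfrac{\bb-s+1}2\big)+A_k+C_k,
\end{equation}
where
\begin{align*}
A_k&=\frac{[n+s-k-1]\,[n+\bc-k-1]\,[2U-k-1]\ \fw(\frac{k+1}2)}{[2U-2k-1]\,[2U-2k-2]},\\
C_k&=\frac{[k]\,[n+\bb-k]\,[n+T-s-k]\ \fw(U-\frac k2)}{[2U-2k]\,[2U-2k-1]}.
\end{align*}
The translation from the usual notation is given in Appendix~\ref{app:dict}. We normalize the ensemble on the line $s$ by using the coordinate
$$
x(s,u)=\frac{\mu(u)-b_n(s)}{a_n(s)},
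$$
and we write $X_s$ and $J_s$ for the linear statistics and the Jacobi matrix in this coordinate. The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:general}
Let $\min(n,\bb,\bc)\to\infty$ and $\eta\to0$. There are numbers $\tau^*_n$, bounded under \eqref{eq:standard}, with the following property. Suppose that $\sigma=\sigma_n\in(0,T)$ is such that $\tau_0(\sigma)-\tau_n^*$ is bounded, and that $s$ is an integer with $|s-\sigma|\le1$. Then $\ell(s)\to\infty$ and, for fixed $j\in\Z$,
$$
\tau_j(s)-\tau_0(\sigma)\to0,\qquad\frac{a_{n+j}(s)}{a_n(s)}\to1,\qquad\frac{b_{n+j}(s)-b_n(s)}{a_n(s)}\to0.
$$
\end{lemma}

\begin{lemma}\label{lem:standard}
Assume \eqref{eq:standard}, and scale $\fw$ so that its maximum on $[\frac12,U-\frac12]$ is $1$.
\begin{enumerate}
\item[(a)] $|\fw'|\le C/n$ on $[0,U]$, and $\fw(u)\ge c\min(u,U-u)/n$ on $[\frac34,U-\frac34]$.
\item[(b)] If $\ell(s)\ge C$, then $a_n(s)^2\asymp n\ell(s)$ and the ensemble on the line $s$ is $c\ell(s)$-regular.
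\item[(c)] Let $s,s'\in[T/3,2T/3]$. Then $\|J_s\|\le C$, and $\tau_j'(s)\asymp1/n$ for $|j|\le cn$. The entries of $J_s-J_{s'}$ with indices within $cn$ of $n$ are $O(|s-s'|/n)$.
\end{enumerate}
\end{lemma}

\subsection{Gaussian Free Field}

Given a shift $\tau_n^*$, let $s(\tau)$ be the largest integer $s\ge0$ with $\tau_0(s)\le\tau_n^*+\tau$. Define
$$
\Phi_n(\tau,x)=\bar X_{s(\tau)}(\one_{(-\infty,x]}),\qquad(\tau,x)\in\R^2,
$$
with $\Phi_n=0$ if $s(\tau)=0$. This is the centered height function in new coordinates:
$$
\bar h(s,u)=\Phi_n\big(\tau_0(s)-\tau_n^*,\,x(s,u)\big).
$$
Let $\Phi$ be the centered Gaussian field on $\R^2$ that vanishes for $|x|\ge2$, and whose covariance between $(\tau,2\cos\theta)$ and $(\tau',2\cos\theta')$, for $\theta,\theta'\in(0,\pi)$, is
\begin{equation}\label{eq:green}
\frac1{\pi^2}\sum_{k\ge1}\frac{e^{-k|\tau-\tau'|}}k\sin k\theta\sin k\theta'=\frac1{2\pi^2}\log\left|\frac{e^{\tau+i\theta}-e^{\tau'-i\theta'}}{e^{\tau+i\theta}-e^{\tau'+i\theta'}}\right|.
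\end{equation}
In the variables $(\tau,\theta)$ this is the Dirichlet Gaussian Free Field on the strip $\R\times(0,\pi)$. These variables are the finite $n$ version of the ones in \cite{DDL}.

\begin{theorem}\label{thm:GFF}
Consider any sequence of admissible models with $n\to\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\min(\bb,\bc)\to\infty$ and $\eta\to0$.
\item[(ii)] For some choice of $\tau_n^*$, we have $\Phi_n\to\Phi$ in distribution in $H^{-\eps}_{\mathrm{loc}}(\R^2)$ for every $\eps>0$.
\end{enumerate}
Under \eqref{eq:standard} one can take $\tau_n^*=0$.
\end{theorem}

One cannot take $\eps=0$, since $\Phi$ is not a function.

\begin{proof}
Assume (i), and take $\tau_n^*$ from Lemma~\ref{lem:general}. A bounded change of $\tau_n^*$ does not affect that lemma, so under \eqref{eq:standard} we may take $\tau_n^*=0$.

We start with tightness. Let $\psi\in C_c^\infty(\R)$. The Fourier transform of $\psi\,\Phi_n(\tau,\cdot)$ at $\xi$ is $\bar X_{s(\tau)}(f_\xi)$, where $f_\xi(y)=\int_y^\infty\psi(x)e^{-i\xi x}dx$. We have $|f_\xi|\le C(1+|\xi|)^{-1}$ and $|f_\xi'|\le C$. After subtracting a multiple of a fixed smooth step function, which is handled by \eqref{eq:lip}, $f_\xi$ has fixed compact support. Theorem~\ref{thm:var} and \eqref{eq:interp} then give $\Var X_{s(\tau)}(f_\xi)\le C(1+|\xi|)^{-1}$. Hence
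$$
\E\|\psi\,\Phi_n(\tau,\cdot)\|^2_{H^{-\eps}(\R)}\le C\int(1+|\xi|)^{-1-2\eps}d\xi<\infty,
$$
uniformly in $n$ and $\tau$. Since $L^2(\R;H^{-\eps}(\R))\subset H^{-\eps}(\R^2)$, Rellich's theorem gives tightness in $H^{-2\eps}_{\mathrm{loc}}(\R^2)$.

To identify the limit, let $\phi\in C_c^\infty(\R^2)$ be real. Then
$$
\langle\Phi_n,\phi\rangle=\int\bar X_{s(\tau)}(g_\tau)\,d\tau,\qquad g_\tau(y)=\int_y^\infty\phi(\tau,x)\,dx .
$$
By Lemma~\ref{lem:general} and \eqref{eq:D}, Theorem~\ref{thm:CLT} applies to any finite set of values of $\tau$. By \eqref{eq:lip} and Lemma~\ref{lem:tilt}(a), each moment of $\bar X_{s(\tau)}(g_\tau)$ is bounded uniformly in $n$ and $\tau$. By dominated convergence, the moments of $\langle\Phi_n,\phi\rangle$ tend to those of a centered Gaussian variable with variance
$$
\iint\sum_{k\ge1}ke^{-k|\tau-\tau'|}\hat g_\tau(k)\hat g_{\tau'}(k)\,d\tau d\tau'.
$$
Integration by parts gives $\hat g_\tau(k)=-\frac1{\pi k}\int_{-2}^2\phi(\tau,x)\sin k\theta\,dx$ with $x=2\cos\theta$. By \eqref{eq:green}, the variance is that of $\langle\Phi,\phi\rangle$. This proves (ii).

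Now suppose that (i) fails. If $\min(\bb,\bc)$ is bounded along a subsequence, then so is the number of holes on each line. The $\Phi_n$ are then uniformly bounded functions, and cannot converge to $\Phi$. Otherwise $\eta\ge\eta_0>0$ along a subsequence, since imaginary $\eta$ always tend to zero. Then $\tau_0'\ge\eta_0$. Along a further subsequence, $\partial_\tau\Phi_n=0$ for $\tau$ in a fixed open interval, which is false for $\Phi$.
\end{proof}

\subsection{Maximum of the height function}

\begin{theorem}\label{thm:max}
Consider any sequence of admissible models satisfying \eqref{eq:standard}. For every $\eps>0$ there is $c>0$ such that, for large $n$,
$$
\PP\Big(\Big|\frac{\max\bar h}{\log n}-\frac{\sqrt2}\pi\Big|>\eps\Big)\le n^{-c},
$$
where the maximum is over all lattice vertices in the hexagon. The same holds for $-\bar h$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:max}}\label{sec:max}

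We assume \eqref{eq:standard} throughout and treat $\bar h$; the proof for $-\bar h$ is the same. We write $\Lambda(Y)=\log\E e^Y$ and $\lambda_*=2\sqrt2\,\pi$.

\subsection{The upper bound}

On the boundary of the hexagon $\bar h=0$. Let $(s,u)$ be an interior vertex, and put $r=\min(u,U-u)/n\ge1/n$. We claim that, for fixed $\lambda$ and uniformly in the vertex,
\begin{equation}\label{eq:onepoint}
\Lambda(\lambda\bar h(s,u))\le\frac{\lambda^2}{4\pi^2}\log\frac nr+o(\log n).
\end{equation}
If $\ell(s)\le\sqrt{\log n}$, the line has at most $\sqrt{\log n}$ holes and the claim is trivial. Otherwise we apply Theorem~\ref{thm:count} with $L=c\ell(s)$ and $x_0=x(s,u)$. By Lemma~\ref{lem:standard}, $\epsilon_0\ge c\,\fw(u)/a_n(s)$, and therefore
$$
\frac1{L\epsilon_0^2}\le\frac{Cn}{\fw(u)^2},\qquad\fw(u)\ge cr.
$$
This proves \eqref{eq:onepoint} if $r$ is bounded below. If $r$ is small, then $s$ is within $2rn$ of $\bb$ or $\bc$, so that $a_n(s)\asymp n$. Integrating $\fw$ from $u$ towards the nearby corner gives $\rho\le Cr(\fw(u)+Cr)\le C\fw(u)^2$. Hence $\sqrt\rho/(L\epsilon_0^2)\le Cn/r$, and \eqref{eq:onepoint} follows in this case too.

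There are $O(nr)$ vertices with a given ordinate $u$, so the sum of $r^{-2}$ over all interior vertices is $O(n^2\log n)$. Since $\lambda_*^2/4\pi^2=2$, Markov's inequality gives
$$
\PP(\max\bar h\ge y\log n)\le n^{-\lambda_*y+o(1)}\sum_{(s,u)}(n/r)^2=n^{4-\lambda_*y+o(1)}.
$$
As $4/\lambda_*=\sqrt2/\pi$, this is the upper bound.

\subsection{Superposition of two tilings}

Let $h_1,h_2$ be the heights of two independent tilings, viewed as dimer covers of the honeycomb graph. Their superposition consists of double edges and disjoint loops; see for example \cite{Ke}. Exchanging the two covers along a loop preserves the product of their weights. Hence, given the superposition, $h_1+h_2$ is determined and
\begin{equation}\label{eq:loops}
h_1(v)-h_2(v)=\sum_{\omega\text{ surrounds }v}\sigma_\omega,
\end{equation}
where the $\sigma_\omega$ are independent uniform signs attached to the loops $\omega$.

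The next lemma replaces Lemma~\ref{lem:tilt}(a) for observables that involve several lines. Its use of a zero-free strip and of positive harmonic functions is in the spirit of \cite{MS}.

\begin{lemma}\label{lem:LY}
Let $Y=\sum_v\gamma_v\bar h(v)$ with real $\gamma_v$ and $\sum|\gamma_v|\le1$. Then $\Lambda(\lambda Y)\le\frac12\lambda^2e^{4|\lambda|}\Var Y$ for all real $\lambda$.
\end{lemma}

\begin{proof}
Let $Y_1,Y_2$ be the values of $Y$ in the two tilings, and let $\gamma(\omega)\in[-1,1]$ be the sum of the $\gamma_v$ inside the loop $\omega$. By \eqref{eq:loops},
$$
\big|\E e^{(\lambda+iy)Y}\big|^2=\E\Big[e^{\lambda(Y_1+Y_2)}\prod_\omega\cos(y\gamma(\omega))\Big].
$$
For $|y|<\pi/2$ this is positive and nonincreasing in $|y|$. So $F(z)=\log\E e^{zY}$ is analytic in that strip, and $\Im F'=-\partial_y\Re F\ge0$ in its upper half. For real $\lambda$ and $k\ge1$,
$$
\frac{F^{(k+1)}(\lambda)}{k!}=\frac2\pi\int_0^\pi\Im F'(\lambda+e^{i\theta})\sin k\theta\,d\theta .
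$$
Since $|\sin2\theta|\le2\sin\theta$, we get $|F'''|\le4F''$ on $\R$. Thus $F''(\lambda)\le e^{4|\lambda|}\Var Y$, and we integrate twice.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $\mathcal M=\max\bar h$. For every $\eps>0$ there is $c>0$ such that, for large $n$ and all $t$,
$$
\PP(\mathcal M\ge t)\,\PP(\mathcal M\le t-2\eps\log n)\le n^{-c}.
$$
\end{lemma}

\begin{proof}
Let $N(v)$ be the number of loops around $v$. By \eqref{eq:loops} and \eqref{eq:onepoint},
$$
\E(\cosh1)^{N(v)}=\E e^{\bar h(v)}\,\E e^{-\bar h(v)}\le n^C.
$$
So there is $C_1$ such that $\max_vN(v)\le C_1\log n$ with probability at least $1-1/n$. Condition on a superposition with this property. Then $\mathcal M_1=\max(h_1-\E h)$ is a convex function of the signs, with Euclidean Lipschitz constant at most $\frac12\sqrt{C_1\log n}$. The corresponding maximum $\mathcal M_2$ is the same function evaluated at the opposite signs.

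By Talagrand's inequality \cite{Ta}, a convex $1$-Lipschitz function of independent signs deviates from its median by $y$ or more with probability at most $4e^{-y^2/16}$. Hence
$$
\PP(|\mathcal M_1-\mathcal M_2|\ge2\eps\log n)\le8n^{-\eps^2/(4C_1)}+1/n.
$$
Since $\mathcal M_1$ and $\mathcal M_2$ are independent copies of $\mathcal M$, the lemma follows.
\end{proof}

\subsection{Exponential moments on one and two lines}

Fix a large integer $K$, on which the constants in this subsection may depend. Put $\delta_i=n^{-i/K}$ for $0\le i\le K-1$. Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$, to $\frac12$ on $[-\frac12,\frac12]$, and to $0$ on $[1,\infty)$. Put $\varphi_{x,\delta}=\varphi((\cdot-x)/\delta)$. Note that $\bar X_s(\varphi_{x,\delta})$ is a convex combination of values of $\bar h$ on the line $s$. Define
$$
\mathcal V=\{(s,x):\ s\in[T/3,2T/3]\cap\Z,\ \ x\in[-1,1]\cap n^{-1}\Z\},
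$$
and, for $v=(s,x)\in\mathcal V$ and $1\le i\le K-1$,
$$
Y_i(v)=\bar X_s(\varphi_{x,\delta_i}-\varphi_{x,\delta_{i-1}}).
$$
All estimates below are uniform over $\mathcal V$.

\begin{lemma}\label{lem:one}
For fixed real $\lambda_i$, the sum $Y=\sum_i\lambda_iY_i(v)$ satisfies $\Var Y=O(\log n)$ and
$$
\Lambda(Y)=\frac{\log n}{4\pi^2K}\sum_i\lambda_i^2+o(\log n).
$$
\end{lemma}

\begin{proof}
Write $v=(s,x_0)$ and $Y=\bar X_s(g)$. The function $g$ equals $\mp\lambda_i/2$ on the interval $I_i^\pm=\{\delta_i\le\pm(x-x_0)\le\delta_{i-1}/2\}$. We compute $\Var_{tg}X_s(g)$ from \eqref{eq:var}, for $0\le t\le1$.

Suppose that $g(x)\ne g(y)$, and that $x,y$ do not lie in a common set $I_i^-\cup I_i^+$. Then, for some $i$, one of the points is within $\delta_i$ of $x_0$ and the other is at distance at least $\delta_i/2$ from $x_0$. For such pairs $|g(x)-g(y)|\le C\min(1,|x-y|/\delta_i)$, so they contribute $O(1)$ by \eqref{eq:local}. The other pairs contribute $\sum_i2\lambda_i^2\,\nu_{tg}(I_i^-\times I_i^+)$. Again by \eqref{eq:local}, the sets $I_i^-\times I_i^+$ and $\Sigma(\delta_i,\delta_{i-1}/2)$ differ by a set of mass $O(1)$. Proposition~\ref{prop:scales} now gives
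$$
\Var_{tg}X_s(g)=\frac{\log n}{2\pi^2K}\sum_i\lambda_i^2+o(\log n),
$$
and we conclude by \eqref{eq:laplace}.
\end{proof}

For two distinct lines $s,s'$, let $D$ be the rectangular diagonal matrix with entries $D_k$, scaled so that $D_{n-1}=1$. We use subscripts $P$ and $Q$ for the blocks of a matrix. Put $A=e^{f(J_s)}$ and $B=e^{g(J_{s'})}$. Andr\'eief's identity applied to \eqref{eq:extended} gives $\E e^{X_s(f)+X_{s'}(g)}=\det(ADB)_{PP}/\det D_P$. Therefore
\begin{equation}\label{eq:two}
\frac{\E e^{X_s(f)+X_{s'}(g)}}{\E e^{X_s(f)}\,\E e^{X_{s'}(g)}}=\det\big(I+A_{PP}^{-1}A_{PQ}\,D_Q\,B_{QP}B_{PP}^{-1}\,D_P^{-1}\big).
\end{equation}
The next two lemmas say that two lines decouple on scales below their distance, and agree on scales above it.

\begin{lemma}\label{lem:far}
Let $(s,x),(s',x)\in\mathcal V$ and $\delta_{K-1}\le\delta\le\min(1,|s-s'|/n)$. Let $f,g$ be real and bounded by $M$, with $g$ supported in $I=[x-\delta,x+\delta]$. Then
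$$
\Lambda\big(\bar X_s(f)+\bar X_{s'}(g)\big)\le\Lambda(\bar X_s(f))+\Lambda(\bar X_{s'}(g))+C_M\sqrt{\Var X_s(f)}.
$$
\end{lemma}

\begin{proof}
In \eqref{eq:two} we have $\|A_{PP}^{-1}\|,\|B_{PP}^{-1}\|\le e^M$ and $\|D_P^{-1}\|\le1$. By \eqref{eq:var}, $\|A_{PQ}\|_2^2\le e^{2M}\Var X_s(f)$. Moreover, $B_{QP}=Q\one_I(J_{s'})(B-1)P$. Since $\log|\det(1+Z_1Z_2)|\le\|Z_1\|_2\|Z_2\|_2$, it suffices to bound
$$
\|D_QQ\one_I(J_{s'})\|_2^2=\sum_{k\ge n}D_k^2\,\one_I(J_{s'})_{kk}.
$$
Let $n\le k\le n+cn$ with $c$ small. The ensemble with the same weight and $k$ points is, after normalization, $c'n$-regular, and $x$ is mapped into $[-\frac32,\frac32]$. So Lemma~\ref{lem:weyl} and \eqref{eq:schur} give $\one_I(J_{s'})_{kk}\le2\delta\Im R_{kk}(x+i\delta)\le C\delta$. In the same range, $D_k\le e^{-c\delta(k-n)}$ by \eqref{eq:D} and Lemma~\ref{lem:standard}(c). For larger $k$ we have $D_k\le e^{-c\delta n}$ by monotonicity. The sum is therefore $O(1)$.
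\end{proof}

\begin{lemma}\label{lem:near}
Let $(s,x),(s',x)\in\mathcal V$ and $\max(\delta_{K-1},|s-s'|/n)\le\delta\le1$. Then
$$
\Var\big(X_s(\varphi_{x,\delta})-X_{s'}(\varphi_{x,\delta})\big)=O((\log\log n)^2).
$$
\end{lemma}

\begin{proof}
The function $\varphi(t)-\frac12+\frac1\pi\arctan t$ belongs to $H^1$. By Theorem~\ref{thm:var} and \eqref{eq:lip}, we may therefore replace $\varphi_{x,\delta}$ by
\begin{equation}\label{eq:poisson}
\frac1\pi\arctan(\cdot-x)-\frac1\pi\arctan\frac{\cdot-x}\delta=-\frac1\pi\int_\delta^1\Re r_{x+iy}\,dy,
\end{equation}
at a cost of $O(1)$ in the standard deviation. Let $z=x+iy$ with $\delta\le y\le1$, and let $F_s=Q(J_s-z)^{-1}P$, padded with zeros where necessary. By Lemma~\ref{lem:local}, $\|F_s\|_2\le1/y$. Taking the term of \eqref{eq:two} that is bilinear in $f$ and $g$, we find
\begin{equation}\label{eq:diff}
\Var\big(X_s(r_z)-X_{s'}(r_z)\big)=\|F_s-F_{s'}\|_2^2+2\Re\Tr F_s^*\big(F_{s'}-D_QF_{s'}D_P^{-1}\big).
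\end{equation}

For a Jacobi matrix of bounded norm, the Combes--Thomas estimate gives $|R_{lk}(z)|\le Cy^{-1}e^{-cy|l-k|}$. So the entries of $F_{s'}$ with $l-k>y^{-1}\log^2n$ are smaller than any power of $n$. For the other entries, $0\le1-D_l/D_k\le C\delta y^{-1}\log^2n$. The last term in \eqref{eq:diff} is thus $O(\delta y^{-3}\log^2n)$.

By the same estimate and the resolvent identity, restricting $J_s$ and $J_{s'}$ to the indices within $cn$ of $n$ changes $F_s$ and $F_{s'}$ by less than any power of $n$. By Lemma~\ref{lem:standard}(c), the restricted resolvents differ by $O(\delta/y^2)$ in operator norm. Their off-diagonal blocks have rank one, so $\|F_s-F_{s'}\|_2\le C\delta/y^2$.

The square root of \eqref{eq:diff} is therefore at most $Cy^{-1}\min(1,\sqrt{\delta/y}\,\log n)$. Its integral over $[\delta,1]$ is $O(\log\log n)$, and we conclude by \eqref{eq:poisson}.
\end{proof}

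\subsection{The lower bound}

For $v\in\mathcal V$, let $E_v$ be the event that $Y_i(v)>\frac{\sqrt2}{\pi K}\log n$ for all $1\le i\le K-1$.

\medskip
\noindent\textbf{Step 1: one point.} We combine Lemma~\ref{lem:one} with the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}. Along any sequence of points $v$, the vector $(Y_i(v)/\log n)_i$ satisfies a large deviation principle with speed $\log n$ and rate function $\pi^2K\sum y_i^2$. Hence $\PP(E_v)\ge n^{-2(K-1)/K-o(1)}$ uniformly in $v$. Since $|\mathcal V|\asymp n^2$, we have $\sum_v\PP(E_v)\ge1$ for large $n$.

\medskip
\noindent\textbf{Step 2: two points.} Let $v=(s,x)$ and $v'=(s',x')$. Let $k$ be the least index with $\delta_k\le\max(|s-s'|/n,\,|x-x'|/4)$, and let $j\ge k$ be the least index with $\delta_j\le|s-s'|/n$. In either case we take $K-1$ if there is no such index. Put
$$
S=\sum_{i=1}^{K-1}Y_i(v),\qquad S_1=\sum_{k<i<j}Y_i(v'),\qquad S_2=\sum_{i>j}Y_i(v'),\qquad\tilde S_1=\sum_{k<i<j}Y_i(s,x').
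$$
Let $\mathfrak n$ be the total number of terms in $S$, $S_1$ and $S_2$, so that $\mathfrak n\ge2K-3-k$. We claim that, for fixed $\lambda$,
\begin{equation}\label{eq:decouple}
\Lambda\big(\lambda(S+S_1+S_2)\big)\le\frac{\lambda^2\mathfrak n}{4\pi^2K}\log n+o(\log n).
\end{equation}

The sums telescope, so $\Var(S_1-\tilde S_1)=o(\log n)$ by Lemma~\ref{lem:near}. By Lemma~\ref{lem:LY}, $\Lambda(\lambda'(S_1-\tilde S_1))=o(\log n)$ for every fixed $\lambda'$. By H\"older's inequality with an exponent close to $1$, it suffices to prove \eqref{eq:decouple}, for all $\lambda$, with $\tilde S_1$ in place of $S_1$. Lemma~\ref{lem:far} then splits off $S_2$ at a cost of $O(\sqrt{\log n})$.

It remains to separate $S$ and $\tilde S_1$, which live on the same line. If $\tilde S_1$ is not an empty sum, then $|x-x'|\ge4\delta_k$. The test function of $\tilde S_1$ is supported within $\delta_k$ of $x'$, and $\varphi_{x,\delta_{K-1}}$ is constant within $2\delta_k$ of $x'$. By \eqref{eq:local}, the covariance of $\tilde S_1$ and $X_s(\varphi_{x,\delta_{K-1}})$ is $O(1)$ under any tilt. By \eqref{eq:lip} and Lemma~\ref{lem:tilt}(a), the covariance of $\tilde S_1$ and $X_s(\varphi_{x,1})$ is $O(\sqrt{\log n})$ under bounded tilts. Thus $\partial_t\partial_{t'}\Lambda(tS+t'\tilde S_1)=O(\sqrt{\log n})$ for bounded $t,t'$, and
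$$
\Lambda(\lambda(S+\tilde S_1))=\Lambda(\lambda S)+\Lambda(\lambda\tilde S_1)+o(\log n).
$$
Now \eqref{eq:decouple} follows from Lemma~\ref{lem:one}. Markov's inequality with $\lambda=\lambda_*$ gives
$$
\PP(E_v\cap E_{v'})\le n^{-2\mathfrak n/K+o(1)}\le n^{-4+(2k+6)/K+o(1)}.
$$

\medskip
\noindent\textbf{Step 3: conclusion.} The number of pairs $(v,v')$ with a given $k$ is $O(n^{4-(2k-2)/K})$. Hence $\sum_{v,v'}\PP(E_v\cap E_{v'})\le n^{8/K+o(1)}$. By Step 1 and the Cauchy--Schwarz inequality, $\PP(\bigcup_vE_v)\ge n^{-8/K-o(1)}$. On $E_v$ we have
$$
\mathcal M\ge\bar X_s(\varphi_{x,\delta_{K-1}})\ge\frac{\sqrt2}\pi\Big(1-\frac1K\Big)\log n+\bar X_s(\varphi_{x,1}).
$$
By \eqref{eq:lip} and Lemma~\ref{lem:tilt}(a), the last term exceeds $-K^{-1}\log n$ for all $v\in\mathcal V$, except with probability $O(n^{-10})$. So, for large $n$,
$$
\PP\Big(\mathcal M\ge\Big(\frac{\sqrt2}\pi-\frac2K\Big)\log n\Big)\ge n^{-9/K}.
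$$
Given $\eps>0$, let $c$ be as in Lemma~\ref{lem:conc}, and note that it does not depend on $K$. Choose $K$ with $2/K<\eps$ and $9/K<c/2$. Then
$$
\PP\big(\mathcal M\le(\sqrt2/\pi-3\eps)\log n\big)\le n^{-c/2}.
$$
This completes the proof of Theorem~\ref{thm:max}. \qed

\appendix

\section{Recurrence coefficients of the $q$-Racah process}\label{app}

The addition formulas give $\mu(u)-\mu(v)=[u-v]\,\fw(\frac{u+v}2)$ and
\begin{equation}\label{eq:three}
[y+k]\,\fw\big(\tfrac{k+1}2\big)-[k]\,\fw\big(\tfrac{y+k+1}2\big)=[y]\,\fw\big(\tfrac12\big).
\end{equation}
If $\phi''=\beta^2\phi$, with $\beta$ real or imaginary, and $\phi>0$ on $(x-r,x+r)$, then
\begin{equation}\label{eq:logder}
|\phi'(x)/\phi(x)|\le|\beta|+1/r.
\end{equation}
Indeed, $\phi(x\pm r)=\phi(x)\cosh\beta r\pm\phi'(x)\beta^{-1}\sinh\beta r\ge0$. This bound applies both to $[\,\cdot\,]$ and to $\fw$.

\subsection{Derivation of \eqref{eq:rec}}\label{app:dict}

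By scaling and continuity we may assume that $\fw$ equals \eqref{eq:weight}. First let $s\le\bb$, and write the positions on the line as $u=u_0+y$, where $u_0=(\bb-s+1)/2$. By \cite[Section 4]{BGR}, the orthogonal polynomials are the $q$-Racah polynomials in $\bq^{-y}+\gamma\delta\bq^{y+1}$ with
$$
\alpha=\bq^{-n-\bc},\qquad\beta=\bq^{-n-\bb},\qquad\gamma=\bq^{-n-s},\qquad\delta=\kappa^2\bq^{n-\bc}.
$$
With $\varrho=2\eta\kappa\bq^{(1-s-\bc)/2}$ we have
$$
\bq^{-y}+\gamma\delta\bq^{y+1}-(1+\gamma\delta\bq)=\varrho\,(\mu(u)-\mu(u_0)).
$$
Substituting $1-\bq^{-x}=2\eta\bq^{-x/2}[x]$ shows that the coefficients called $A_k$ and $C_k$ in \cite[Section 14.2]{KLS} are $-\varrho$ times ours. This gives \eqref{eq:rec} for $s\le\bb$.

For $s\ge\bb$ we use the reflection $(s,\bb,\bc)\mapsto(T-s,\bc,\bb)$, which we denote by a tilde. It leaves $A_{k-1}C_k$ unchanged. With $y=2U-2k-1$, the addition formulas and \eqref{eq:three} give
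$$
(A_k-\tilde A_k)+(C_k-\tilde C_k)=\frac{[s-\bb]}{[y]}\Big([y+k]\,\fw\big(\tfrac{k+1}2\big)-[k]\,\fw\big(U-\tfrac k2\big)\Big)=[s-\bb]\,\fw\big(\tfrac12\big).
$$
The right-hand side equals $\mu(\frac{s-\bb+1}2)-\mu(\frac{\bb-s+1}2)$. So the expression for $b_k$ is invariant too, and \eqref{eq:rec} holds for all $s$.

\subsection{Proof of Lemma~\ref{lem:general}}

The statement is invariant under the reflection $s\mapsto T-s$ and under the rotation $(s,u)\mapsto(T-s,U-u)$. We may thus assume that $[\bb]\ge[\bc]$ and $\fw(U-\frac n2)\ge\fw(\frac n2)$. Define $\tau_n^*$ by
$$
e^{2\tau_n^*}=\frac{[n]\,[\bb]\,\fw(U-\frac n2)}{[n+T]\,[\bc]\,\fw(\frac n2)}.
$$
By \eqref{eq:three} with $k=n-1$ and $y=T$, we have $\fw(U-\frac n2)/\fw(\frac n2)\le[n+T-1]/[n-1]$. Let $\vartheta(x)$ be the logarithmic derivative of $[x]$. Then \eqref{eq:logder} gives
\begin{align*}
\frac{e^{-2\tau_n^*}}{[T]}&\le\frac{[n+T]}{[n][T]}=\vartheta(n)+\vartheta(T)\to0,\\
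\frac{e^{2\tau_n^*}}{[T]}&\le\frac{(1+o(1))[\bb]}{[\bc][T]}=(1+o(1))(\vartheta(\bc)-\vartheta(T))\to0.
\end{align*}
If $\sigma$ or $T-\sigma$ were bounded along a subsequence, then $e^{2\tau_0(\sigma)}[T]$ or $e^{-2\tau_0(\sigma)}[T]$ would be bounded along it. This contradicts the two limits, so $\ell(s)\to\infty$.

For $k=n+O(1)$, the argument of each factor in $A_k$, $C_k$ and $\tau_j(s)$ is now at a diverging distance from the ends of the interval on which that factor is positive. By \eqref{eq:logder},
$$
\frac{A_{n+j}}{A_n}\to1,\qquad\frac{C_{n+j}}{C_n}\to1,\qquad\tau_j(s)-\tau_0(\sigma)\to0,\qquad\frac{A_n}{C_n}=(1+o(1))e^{2(\tau_0(\sigma)-\tau_n^*)}\asymp1.
$$
The limits in the lemma follow from \eqref{eq:rec}. Under \eqref{eq:standard}, the brackets in $e^{2\tau_n^*}$ are of order $n$, and the two values of $\fw$ are comparable by Lemma~\ref{lem:standard}(a). So $\tau_n^*$ is bounded. \qed

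\subsection{Proof of Lemma~\ref{lem:standard}}

The functions $W(t)=\fw(\frac12+(U-1)t)$ solve $W''=\beta^2W$ with bounded $\beta$. On $[0,1]$ they are nonnegative with maximum $1$. Such functions form a compact family in $C^1$, and none of them has a double zero. Hence $|W'|\le C$ on bounded sets and $W(t)\ge c\min(t,1-t)$ on $[0,1]$. This is (a).

Let $|k-n|\le\ell(s)/2$ with $\ell(s)$ large. Every bracket in $A_k$ and $C_k$ is comparable to its argument, and by (a) the values of $\fw$ are of order one. Only the two brackets that contain $s$ can be of smaller order than $n$. Hence $a_k^2\asymp s(T-s)\asymp n\ell(s)$. Regard $k$ and $s$ as real variables. The partial derivatives of $\log a_k$ are $O(1/\ell(s))$ by \eqref{eq:logder}, and those of $A_k$, $C_k$ and $b_k$ are $O(1)$. Since $a_n\ge c\ell(s)$, this proves (b) and the last assertion of (c).

For $s\in[T/3,2T/3]$ we have $a_n\asymp n$, and $\mu$ varies by $O(n)$ on $[0,U]$. So $\|J_s\|\le C$. The estimate on $\tau_j'$ follows from \eqref{eq:D}. \qed

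\end{document}
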